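\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}[1]{\left\|#1\right\|}

\title[Maps with logarithmically bounded powers]{Circle maps with logarithmically bounded powers are piecewise linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Beurling--Helson theorem, a continuous self-map $\varphi$ of the circle is linear if the Wiener norms of $e^{in\varphi}$ are bounded. We prove Kahane's conjecture that growth of order $o(\log n)$ already forces linearity. We also settle the critical rate: the norms are $O(\log n)$ exactly when $\varphi$ is piecewise linear. Both results are obtained for maps from a torus of any dimension to the circle. It follows that $\limsup_n\|e^{in\varphi}\|/\log n\geq 2/\pi$ for every nonlinear $\varphi$, and this constant is optimal.
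\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$. The \emph{Wiener algebra} $A(\T^d)$ consists of the continuous functions on $\T^d$ for which
\[
\n{f}_{A(\T^d)}=\sum_{k\in\Z^d}|\hat f(k)|
\]
is finite. A continuous map $\varphi:\T^d\to\T$ is called \emph{linear} if $\varphi(x)=\langle k,x\rangle+c$ for some $k\in\Z^d$ and $c\in\T$. In that case every power $e^{in\varphi}$ has norm one. Beurling and Helson \cite{BH} proved a strong converse: if these norms are bounded, then $\varphi$ is linear. This is the fact that determines the endomorphisms of $A(\T)$.

It is natural to ask how slowly the norms can grow when $\varphi:\T\to\T$ is not linear. Kahane \cite{Kahane56} showed that they have order $\log n$ when $\varphi$ is piecewise linear and not linear. In his 1962 ICM address he conjectured that $o(\log n)$ is possible only for linear maps \cite{KahaneICM}; see also \cite[Chapter VI]{KahaneBook}. Lebedev \cite{Lebedev12} was the first to allow unbounded growth, namely $o((\log\log n/\log\log\log n)^{1/12})$. The strongest earlier result that we know of is due to Konyagin and Shkredov \cite{KS}, who allow
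\[
o\big((\log n)^{1/22}(\log\log n)^{-3/11}\big).
\]
Both papers depend on lower bounds for Wiener norms of subsets of $\Z/p\Z$. Our first theorem proves the conjecture.

\begin{theorem}\label{ThmKahane}
Let $\varphi:\T^d\to\T$ be continuous. If $\n{e^{in\varphi}}_{A(\T^d)}=o(\log n)$ as $n\to\infty$, then $\varphi$ is linear.
\end{theorem}

The second half of the paper concerns the rate $\log n$ itself. Lebedev \cite{Lebedev10} showed that, for any sequence $\gamma(n)\to\infty$, there is a nowhere linear map of the circle whose norms are $O(\gamma(n)\log n)$. We show that the factor $\gamma(n)$ cannot be removed, and we find all the maps of logarithmic growth. Below, a \emph{piecewise linear} function on $\T$ is continuous and has finitely many pieces.

\begin{theorem}\label{ThmCritical}
Let $\varphi:\T^d\to\T$ be continuous. Then $\n{e^{in\varphi}}_{A(\T^d)}=O(\log n)$ as $n\to\infty$ if and only if
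\[
\varphi(x)=\langle k,x\rangle+g(\langle l,x\rangle)
\]
for some $k,l\in\Z^d$ and some piecewise linear function $g:\T\to\R$.
\end{theorem}

For $d=1$, this says that the norms are $O(\log n)$ exactly when $\varphi$ is piecewise linear. It also gives the best constant in Theorem \ref{ThmKahane} (Corollary \ref{CorSharp}).

The proof resembles that of the theorem of Braga and Ch\'avez-Dom\'inguez that completely coarse maps between operator spaces are real affine \cite{BCD}. Their argument has two steps. First, where the midpoint identity fails, they add a linear map to make the two end values equal. The failure then becomes a fold, like that of $|x|$ at $0$. Second, they repeat the fold with the signs of an $m\times m$ Hadamard matrix. That matrix has norm $\sqrt m$, while the fold turns it into the matrix of ones, which has norm $m$. No uniform bound survives this gap.

Both steps have analogues here, although we use no theorem from \cite{BCD}. Near a fold, $\varphi$ stays on one side of a line. Hence $e^{it\varphi}$ has one-sided spectrum \emph{in the variable $t$}, and Hardy's inequality shows that each fold costs a fixed multiple of $\log n$. This proves Theorem \ref{ThmKahane}. For Theorem \ref{ThmCritical} we test $m$ folds at once and use the gap between $\sqrt m$ and $m$. In place of a Hadamard matrix we use a trigonometric polynomial that has $m$ coefficients of size about one, with prescribed phases, and supremum norm $O(\sqrt m)$. Such a polynomial needs additional frequencies, and we arrange for these to detect only regions where $\varphi$ is affine.

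The two analytic tools are classical. Hardy's inequality underlies the solution of Littlewood's conjecture by McGehee, Pigno and Smith \cite{MPS}, and its vector-valued forms were studied by Blasco and Pe\l czy\'nski \cite{BP}. The polynomials come from a recursion of the kind used by Cohen \cite{Cohen}, Davenport \cite{Davenport} and Fournier \cite{Fournier}.

\section{Preliminaries}

A continuous map $\T^d\to\T$ can be written as $\langle k,x\rangle+\varphi_0(x)$, with $k\in\Z^d$ and $\varphi_0:\T^d\to\R$ continuous. Removing the first term does not change the norms in question. \emph{We may therefore work with real-valued $\varphi$}, which we also view as periodic functions on $\R^d$.

\subsection{Fourier algebras}
The algebra $A(\R)$ consists of the functions $f(x)=\int F(\xi)e^{i\xi x}\,d\xi$ with $F\in L^1(\R)$, normed by $\n{f}_{A(\R)}=\n{F}_1$. This norm dominates the supremum norm. It is unchanged by translations, dilations, complex conjugation and multiplication by characters. We put $I=[0,1]$ and let $A(I)$ be the algebra of restrictions to $I$, with the quotient norm.

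Fix once and for all a smooth function $\rho$ on $\R$ which vanishes outside $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. Write
\begin{equation}\label{EqRho}
\rho(u)=\int_\R\omega(s)e^{isu}\,ds,\qquad \kappa=\int_\R|\omega(s)|\,ds=\n{\rho}_{A(\R)},
\end{equation}
so that $\omega$ is a Schwartz function. Since $2+n|s|\leq n(2+|s|)$ for $n\geq1$, we have
\begin{equation}\label{EqLog}
\int_\R|\omega(s)|\log(2+n|s|)\,ds\leq\kappa\log n+O(1).
\end{equation}

If $f\in A(\T^d)$ and $p,w\in\R^d$, then
\begin{equation}\label{EqLine}
\n{\sigma\mapsto f(p+\sigma w)}_{A(I)}\leq\kappa\n{f}_{A(\T^d)}.
\end{equation}
To see this, expand $f$ in its Fourier series and multiply by $\rho(\sigma-\frac12)$, which equals $1$ on $I$.

The next lemma transfers growth conditions from integer exponents to real ones.

\begin{lemma}\label{LemReal}
Let $\mathcal A$ be $A(\T^d)$ or $A(I)$, and let $\varphi$ be a real continuous function with $e^{in\varphi}\in\mathcal A$ for all large integers $n$. Then $\varphi\in\mathcal A$ and
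\[
\n{e^{it\varphi}}_{\mathcal A}\leq \exp(\n{\varphi}_{\mathcal A})\n{e^{in\varphi}}_{\mathcal A}
\quad\text{whenever } n\geq0 \text{ is an integer and } n\leq|t|\leq n+1.
\]
\end{lemma}

\begin{proof}
We have $e^{i\varphi}=e^{i(n+1)\varphi}\,\overline{e^{in\varphi}}\in\mathcal A$. Near each point, $\varphi$ is a holomorphic function of $e^{i\varphi}$. The Wiener--L\'evy theorem and a partition of unity give $\varphi\in\mathcal A$. For $t\geq0$, the inequality follows by expanding the last factor of $e^{it\varphi}=e^{in\varphi}e^{i(t-n)\varphi}$ in a power series. For $t<0$, take complex conjugates.
\end{proof}

\subsection{Hardy's inequality}
For a Bochner integrable function $h$ on $\R$ with values in a Banach space, we write $\hat h(y)=\int h(s)e^{-isy}\,ds$.

\begin{lemma}\label{LemHardy}
If $h:\R\to A(\R)$ is Bochner integrable and $\hat h(y)=0$ for all $y\leq0$, then
\[
\int_0^\infty\|\hat h(y)\|_{A(\R)}\,\frac{dy}{y}\leq\pi\int_\R\n{h(s)}_{A(\R)}ds.
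\]
\end{lemma}

\begin{proof}
For scalar $h$ this is Hardy's inequality on the line. We recall the reason. Factor $h=h_1h_2$, where $h_1,h_2\in H^2(\R)$ and $\n{h_1}_2^2=\n{h_2}_2^2=\n{h}_1$. Hilbert's inequality and Plancherel's theorem bound the left side by
\[
\frac1{2\pi}\int_0^\infty\!\!\int_0^\infty\frac{|\hat h_1(y)||\hat h_2(y')|}{y+y'}\,dy\,dy'
\leq\frac12\|\hat h_1\|_2\|\hat h_2\|_2=\pi\n{h}_1.
\]
In general, the isometry between $A(\R)$ and $L^1(\R)$ identifies $h$ with a function $H(s,\xi)$ in $L^1(\R^2)$. For almost every $\xi$, the function $H(\cdot,\xi)$ is integrable and its Fourier transform vanishes at every negative rational, hence on $(-\infty,0]$. Apply the scalar inequality and integrate in $\xi$.
\end{proof}

\subsection{A substitute for Hadamard matrices}
Given distinct real numbers $z_1,\dots,z_m$, define finite sets by $S_0=\emptyset$ and
\begin{equation}\label{EqSets}
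D_j=\{z+z'-z_j: z,z'\in S_{j-1}\},\qquad S_j=S_{j-1}\cup\{z_j\}\cup D_j.
\end{equation}
Put $D=D_1\cup\dots\cup D_m$. The sum on the left in the next lemma is trivially at most $m\int\n{h}$. The lemma replaces $m$ by a multiple of $\sqrt m$, at the price of an error term on $D$.

\begin{lemma}\label{LemFlat}
Suppose that none of $z_1,\dots,z_m$ belongs to $D$. Then every Bochner integrable $h:\R\to A(\T^d)$ satisfies
\[
\sum_{j=1}^m\|\hat h(z_j)\|\leq8\sqrt m\,\Big(\int_\R\n{h(s)}ds+\sum_{z\in D}\|\hat h(z)\|\Big).
\]
\end{lemma}

\begin{proof}
Since $A(\T^d)$ is isometric to $\ell^1(\Z^d)$, it is enough to treat scalar $h$ and then sum over the coordinates. Choose $a_j$ of modulus one with $\overline{a_j}\,\hat h(z_j)=|\hat h(z_j)|$. Put $u_j(s)=a_je^{iz_js}$ and $\varepsilon=m^{-1/2}$. Define $Q_0=0$ and
\[
Q_j=\frac{Q_{j-1}+\varepsilon\,(u_j-Q_{j-1}^2\overline{u_j})}{\sqrt{1+4\varepsilon^2}}.
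\]
If $|\zeta|=1$, then $\zeta+\varepsilon(1-\zeta^2)=\zeta(1-2i\varepsilon\operatorname{Im}\zeta)$. By the maximum principle,
\[
|\zeta+\varepsilon(1-\zeta^2)|\leq\sqrt{1+4\varepsilon^2}\qquad(|\zeta|\leq1).
\]
Taking $\zeta=Q_{j-1}\overline{u_j}$, we obtain $|Q_j|\leq1$ by induction.

Also by induction, the frequencies of $Q_{j-1}^2\overline{u_j}$ lie in $D_j$ and those of $Q_j$ lie in $S_j$. As no $z_j$ is in $D$, it follows that
\[
Q_m(s)=\sum_{j=1}^m\lambda_ja_je^{iz_js}+\sum_{z\in D}b_ze^{izs},
\qquad
\lambda_j=\frac{\varepsilon}{(1+4\varepsilon^2)^{(m-j+1)/2}}\geq\frac{1}{e^2\sqrt m}.
\]
Each $b_z$ is the mean value of $Q_m(s)e^{-izs}$, so $|b_z|\leq1$. Finally,
\[
\sum_{j=1}^m\lambda_j|\hat h(z_j)|=\int_\R h\,\overline{Q_m}-\sum_{z\in D}\overline{b_z}\,\hat h(z),
\]
and the lemma follows because $e^2<8$.
\end{proof}

\section{The main result}

This section contains the proof of Theorem \ref{ThmKahane}. We begin with the classical model of a fold, which shows the size of the effect that we have to detect.

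\begin{proposition}\label{PropAbs}
Let $\varphi(x)=|x|$ for $x\in[-\pi,\pi]$. Then $\n{e^{in\varphi}}_{A(\T)}=\frac2\pi\log n+O(1)$.
\end{proposition}

\begin{proof}
For $n\geq1$, the $k$-th Fourier coefficient of $e^{in\varphi}$ equals $\frac12$ if $k=\pm n$. It has modulus $\frac1\pi\big|\frac1{n-k}+\frac1{n+k}\big|$ if $n-k$ is odd, and it vanishes otherwise. The odd differences $n-k$ with $|k|<n$ contribute $\frac2\pi(1+\frac13+\dots+\frac1{2n-1})$ to the norm. Those with $|k|>n$ contribute the same amount, by telescoping.
\end{proof}

The next proposition says that any failure of affinity costs as much, on average, up to an absolute constant. It is essential for Section \ref{SecCritical} that this constant does not depend on the size of the failure.

\begin{proposition}\label{PropFold}
Let $\varphi\in A(I)$ be real and not affine, and suppose that $\n{e^{it\varphi}}_{A(I)}=O(\log|t|)$ as $|t|\to\infty$. Then
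\[
\liminf_{n\to\infty}\frac1{\log n}\int_\R|\omega(s)|\n{e^{ins\varphi}}_{A(I)}ds\geq\frac1{\pi\kappa}.
\]
\end{proposition}

\begin{proof}
Subtracting an affine function from $\varphi$, or replacing $\varphi$ by $-\varphi$, does not change the norms in the statement. We first subtract the affine function that agrees with $\varphi$ at $0$ and $1$. The result is not identically zero. After a change of sign and the addition of a constant, we may therefore assume that
\[
\min_I\varphi=0<\varphi(0)=\varphi(1).
\]
Let $x_0\in(0,1)$ be the leftmost zero of $\varphi$, and choose $r>0$ with $[x_0-r,x_0+r]\subset I$. Put
\[
\chi(x)=\rho\Big(\frac{x-x_0}{r}\Big),\qquad\delta=\varphi\Big(x_0-\frac r2\Big)>0.
\]
Multiplication by $\chi$ maps $A(I)$ into $A(\R)$ with norm at most $\kappa$. By the intermediate value theorem, $\varphi$ takes every value in $[0,\delta]$ on the interval $[x_0-r/2,x_0]$, where $\chi=1$.

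Fix $n\geq 1$ and define $h:\R\to A(\R)$ by
\[
h(s)=\omega(s)e^{is}\,\chi\,e^{ins\varphi}.
\]
This function is continuous, and the growth assumption makes it integrable. By \eqref{EqRho},
\[
\hat h(y)=\chi\cdot\rho(1+n\varphi-y).
\]
If $y\leq0$, then $1+n\varphi-y\geq1$ on $I$, so $\hat h(y)=0$. If $1\leq y\leq1+n\delta$, there is a point at which $\chi=1$ and $\varphi=(y-1)/n$. The function $\hat h(y)$ equals $1$ at that point, so $\|\hat h(y)\|_{A(\R)}\geq1$. Lemma \ref{LemHardy} now gives
\[
\log(1+n\delta)\leq\int_0^\infty\|\hat h(y)\|_{A(\R)}\,\frac{dy}y
\leq\pi\kappa\int_\R|\omega(s)|\n{e^{ins\varphi}}_{A(I)}ds.
\]
Divide by $\log n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmKahane}]
We first prove a local statement:
\begin{equation}\label{EqLocal}
\text{\emph{a continuous $\psi:I\to\R$ with $\n{e^{in\psi}}_{A(I)}=o(\log n)$ is affine.}}
\end{equation}
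By Lemma \ref{LemReal}, we have $\psi\in A(I)$, and for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
\n{e^{it\psi}}_{A(I)}\leq\varepsilon\log(2+|t|)+C_\varepsilon\qquad(t\in\R).
\]
If $\psi$ were not affine, Proposition \ref{PropFold} and \eqref{EqLog} would give $1/(\pi\kappa)\leq\kappa\varepsilon$ for every $\varepsilon>0$. This proves \eqref{EqLocal}.

Now let $\varphi:\T^d\to\R$ satisfy the hypothesis of the theorem. By \eqref{EqLine} and \eqref{EqLocal}, it is affine on every segment in $\R^d$. Since it is bounded, it is constant.
\end{proof}

Only segments were used in this proof, so the theorem extends to other groups. For a locally compact abelian group $G$, let $B(G)$ be the algebra of Fourier--Stieltjes transforms of finite measures on the dual group, with the total variation norm.

\begin{corollary}
Let $G$ be a connected locally compact abelian group and let $u$ be a continuous function of modulus one on $G$. If $\n{u^n}_{B(G)}=o(\log n)$, then $u$ is a constant multiple of a character.
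\end{corollary}

\begin{proof}
Let $x\in G$ and let $\alpha:\R\to G$ be a continuous homomorphism. Write $u(x+\alpha(\sigma))=e^{i\psi(\sigma)}$ with $\psi$ real and continuous. As in \eqref{EqLine}, we have $\n{e^{in\psi}}_{A(I)}\leq\kappa\n{u^n}_{B(G)}$. Hence $\psi$ is affine on $I$ by \eqref{EqLocal}, and
\[
u(x)\,u(x+\alpha(1))=u(x+\alpha(\tfrac12))^2.
\]
Let $\beta$ be a second such homomorphism. Apply this identity to the pairs $(\alpha(1),\beta-\alpha)$ and $(0,\alpha+\beta)$ in place of $(x,\alpha)$. The two right sides agree, so
\[
u(\alpha(1))\,u(\beta(1))=u(0)\,u(\alpha(1)+\beta(1)).
\]
The points $\alpha(1)$ form a dense subgroup of $G$ \cite[(25.20)]{HR}. Thus $u/u(0)$ is a character.
\end{proof}

\section{The critical rate of growth}\label{SecCritical}

We turn to Theorem \ref{ThmCritical}. The main point is that logarithmic growth allows failures of affinity at only finitely many heights.

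\begin{definition}
Let $\varphi:\T^d\to\R$ be continuous. A point is a \emph{corner} of $\varphi$ if it has no neighborhood on which $\varphi$ is affine. We write $Z(\varphi)$ for the set of values that $\varphi$ takes at its corners.
\end{definition}

The corners form a closed set, so $Z(\varphi)$ is compact. The following lemma lets us keep the error term of Lemma \ref{LemFlat} away from it.

\begin{lemma}\label{LemPlace}
Let $Z\subset\R$ be compact and infinite. For every $m$ there are distinct points $z_1,\dots,z_m\in Z$ for which the sets $D_1,\dots,D_m$ in \eqref{EqSets} are disjoint from $Z$.
\end{lemma}

\begin{proof}
Let $v$ be the least accumulation point of $Z$.

Suppose first that $Z\cap(-\infty,v)$ is infinite, so that $Z$ approaches $v$ from below. We choose the $z_j$ successively, keeping $S_j\subset(-\infty,v)$. Given $S_{j-1}$, the set
\[
T=\{z+z'-v:z,z'\in S_{j-1}\}
\]
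is finite and lies in $(-\infty,v)$. None of its points is an accumulation point of $Z$. Hence $T+\delta\subset(-\infty,v)\setminus Z$ for all sufficiently small $\delta>0$. Choose such a $\delta$ for which $z_j=v-\delta$ is a point of $Z$ not chosen before. Then $D_j=T+\delta$ has the required properties.

Suppose next that $Z\cap(-\infty,v)$ is finite. Then $Z$ approaches $v$ from above, and $Z\cap(v-r,v)=\emptyset$ for some $r>0$. Working downward from $j=m$, choose points $z_j=v+\delta_j\in Z$ with
\[
0<\delta_m<2^{-m}r,\qquad0<\delta_{j-1}<\delta_j/2\quad(2\leq j\leq m).
\]
Induction on $j$ in \eqref{EqSets} gives
\[
D_j-v\subset[-(2^j-1)\delta_m,\,0),\qquad S_j-v\subset[-(2^j-1)\delta_m,\,\delta_j].
\]
Indeed, $D_1$ is empty, and for $j\geq2$ the elements of $D_j-v$ lie between $-2(2^{j-1}-1)\delta_m-\delta_j$ and $2\delta_{j-1}-\delta_j<0$. Thus every $D_j$ is contained in $(v-r,v)$.
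\end{proof}

In the second case, Lemma \ref{LemFlat} amounts to a version of Paley's inequality for lacunary coefficients \cite{Paley}.

\begin{proposition}\label{PropFinite}
Let $\varphi:\T^d\to\R$ be continuous. If $\n{e^{in\varphi}}_{A(\T^d)}=O(\log n)$, then $Z(\varphi)$ is finite.
\end{proposition}

\begin{proof}
By Lemma \ref{LemReal}, we have $\varphi\in A(\T^d)$, and there is $K$ such that
\[
\n{e^{it\varphi}}_{A(\T^d)}\leq K\log(2+|t|)\qquad(t\in\R).
\]
Suppose that $Z=Z(\varphi)$ is infinite, and fix $m\geq2$. Take $z_1,\dots,z_m$ from Lemma \ref{LemPlace}, and let $D=D_1\cup\dots\cup D_m$. Choose $0<\eta<\operatorname{dist}(D,Z)$. The constants $C_1,C_2,C_3$ below may depend on all these choices, but not on $t$.

For $t\in\R$, define $h_t:\R\to A(\T^d)$ by
\[
h_t(s)=\eta\,\omega(\eta s)\,e^{i(t+s)\varphi}.
\]
Since $\log(2+|t+s|)\leq\log(2+|t|)+\log(1+|s|)$, we have
\begin{equation}\label{EqTotal}
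\int_\R\n{h_t(s)}_{A(\T^d)}ds\leq\kappa K\log(2+|t|)+C_1.
\end{equation}
By \eqref{EqRho},
\[
\hat h_t(z)=\rho\Big(\frac{\varphi-z}{\eta}\Big)e^{it\varphi}.
\]
We estimate this function from above for $z\in D$, and from below for $z=z_j$.

Let $z\in D$. The compact set $E=\{x:|\varphi(x)-z|\leq\eta\}$ contains no corner. Cover it by finitely many small open balls on each of which $\varphi$ is affine. Take smooth functions supported in these balls whose sum is $1$ on $E$. They split $\hat h_t(z)$ into finitely many terms of the form
\[
\theta(x)e^{it(\langle\xi,x\rangle+c)},
\]
written in local coordinates. Here $\theta$ is smooth and supported in one ball, and $\theta$, $\xi$, $c$ do not depend on $t$. The $k$-th Fourier coefficient of such a term is $O((1+|k-t\xi|)^{-d-1})$, so its norm is bounded uniformly in $t$. Therefore
\begin{equation}\label{EqError}
\sum_{z\in D}\|\hat h_t(z)\|_{A(\T^d)}\leq C_2.
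\end{equation}

Now let $1\leq j\leq m$. Choose a corner at which $\varphi$ equals $z_j$, and a ball around it on which $|\varphi-z_j|\leq\eta/2$. Since $\varphi$ is not affine on this ball, the ball contains a segment $\{p_j+\sigma w_j:\sigma\in I\}$ such that $\varphi_j(\sigma)=\varphi(p_j+\sigma w_j)$ is not affine. On that segment, $\hat h_t(z_j)$ agrees with $e^{it\varphi}$. By \eqref{EqLine},
\begin{equation}\label{EqMain}
\n{e^{it\varphi_j}}_{A(I)}\leq\kappa\,\|\hat h_t(z_j)\|_{A(\T^d)}.
\end{equation}

Lemma \ref{LemFlat} applies because $D$ is disjoint from $Z$. Together with \eqref{EqTotal}, \eqref{EqError} and \eqref{EqMain}, it gives
\[
\sum_{j=1}^m\n{e^{it\varphi_j}}_{A(I)}\leq8\sqrt m\,\kappa^2K\log(2+|t|)+C_3\qquad(t\in\R).
\]
Put $t=ns$, integrate against $|\omega(s)|\,ds$, divide by $\log n$, and let $n\to\infty$. Each $\varphi_j$ satisfies the hypotheses of Proposition \ref{PropFold}, by \eqref{EqLine}. Using that proposition on the left and \eqref{EqLog} on the right, we obtain
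\[
\frac{m}{\pi\kappa}\leq8\sqrt m\,\kappa^3K.
\]
As $\kappa$ and $K$ do not depend on $m$, this is false for large $m$.
\end{proof}

For the converse direction we need Kahane's estimate for piecewise linear functions \cite{Kahane56}. We include the computation in order to record the constant in the lower bound.

\begin{lemma}\label{LemPL}
Let $g:\T\to\R$ be piecewise linear and nonconstant, with $q$ distinct slopes. Then $q\geq2$ and
\[
\frac q\pi\log n-O(1)\leq\n{e^{ing}}_{A(\T)}=O(\log n).
\]
\end{lemma}

\begin{proof}
A nonconstant periodic piecewise linear function has both positive and negative slopes, so $q\geq2$. Put $f=e^{ing}$. Integration over the pieces gives
\[
|\hat f(k)|=O\Big(\sum_\alpha\frac1{1+|k-n\alpha|}\Big),
\]
where $\alpha$ runs over the slopes. Since $f$ is continuous and $f'$ has total variation $O(n^2)$, we also have $|\hat f(k)|=O(n^2/k^2)$. Use the first bound for $|k|\leq n^2$ and the second for the remaining $k$. This proves the upper estimate.

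For the lower estimate, fix $\gamma>0$ smaller than half the distance between any two slopes. The sets $W_\alpha=\{k\in\Z:1\leq|k-n\alpha|\leq\gamma n\}$ are disjoint. Let $X_\alpha\subset\T$ be the set of endpoints of the maximal arcs of slope $\alpha$. Adjacent maximal arcs have different slopes, so each point of $X_\alpha$ is an endpoint of only one of these arcs. For $k\in W_\alpha$, integration over the pieces gives
\[
\hat f(k)=\frac{P(k)}{2\pi i(n\alpha-k)}+O\Big(\frac1n\Big),
\qquad P(k)=\sum_{x\in X_\alpha}\pm e^{ing(x)}e^{-ikx},
\]
with signs independent of $k$. Fix $x_0\in X_\alpha$. Then
\[
\sum_{k\in W_\alpha}|\hat f(k)|\geq\frac1{2\pi}\bigg|\sum_{k\in W_\alpha}\frac{P(k)e^{ikx_0}}{|k-n\alpha|}\bigg|-O(1).
\]
In the last sum, the term $x=x_0$ of $P$ contributes a number of modulus $2\log n+O(1)$. Each other term contributes $O(1)$, by summation by parts on either side of $n\alpha$. Adding over the $q$ slopes finishes the proof.
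\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCritical}]
If $l\neq0$, then $f\mapsto f(\langle l,\cdot\rangle)$ is an isometry from $A(\T)$ into $A(\T^d)$. The stated form of $\varphi$ is therefore sufficient, by Lemma \ref{LemPL}; the cases where $l=0$ or $g$ is constant are trivial.

Conversely, let $\varphi:\T^d\to\R$ be nonconstant with $\n{e^{in\varphi}}_{A(\T^d)}=O(\log n)$. By Proposition \ref{PropFinite}, the set $Z=Z(\varphi)$ is finite. Hence the open set
\[
W=\{x\in\R^d:\varphi(x)\notin Z\}
\]
is nonempty. Let $\Omega$ be one of its components. It contains no corner, so $\varphi$ agrees on $\Omega$ with a single affine function $L$. Let $(a,b)$ be the component of $\R\setminus Z$ containing $\varphi(\Omega)$. On the boundary of $\Omega$ we have $L=\varphi\in Z$. Thus $\Omega$ is both open and closed in the convex set $\{a<L<b\}$, and so equals it. The function $L$ is not constant, since otherwise $\Omega=\R^d$ and $\varphi$ would be constant. As $\varphi$ is bounded, $a$ and $b$ are finite. So $\Omega$ is an open slab between two parallel hyperplanes.

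Slabs that are not parallel intersect. All components of $W$ therefore have a common unit normal $\nu$. A hyperplane orthogonal to $\nu$ either lies in one of these slabs or is disjoint from $W$. In the first case $\varphi$ is constant on it because $L$ is. In the second case $\varphi$ maps it onto a connected subset of the finite set $Z$, so it is again constant. Consequently
\[
\varphi(x)=g_0(\langle\nu,x\rangle)
\]
for a continuous function $g_0:\R\to\R$.

Across each slab, $\varphi$ changes by at least the smallest distance between two points of $Z$. By uniform continuity, the widths of the slabs are bounded below, so only finitely many meet a given bounded set. The function $g_0$ is affine on the intervals corresponding to the slabs. On each remaining interval it takes values in $Z$ and is therefore constant. Hence $g_0$ has finitely many affine pieces on every bounded interval.

Finally, $g_0$ is invariant under translation by the nonzero group $\{2\pi\langle\nu,j\rangle:j\in\Z^d\}$. Since $g_0$ is continuous and nonconstant, this group equals $2\pi\lambda\Z$ for some $\lambda>0$. Then $l=\nu/\lambda$ belongs to $\Z^d$, the function $g(u)=g_0(\lambda u)$ is piecewise linear on $\T$, and $\varphi(x)=g(\langle l,x\rangle)$.
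\end{proof}

Our argument averages over the exponent, so it does not answer the following question.

\begin{question}
Does every nonlinear continuous map $\varphi:\T\to\T$ satisfy
\[
\liminf_{n\to\infty}\frac{\n{e^{in\varphi}}_{A(\T)}}{\log n}>0\,?
\]
\end{question}

\subsection{Applications}
The classification gives the sharp form of Kahane's conjecture.

\begin{corollary}\label{CorSharp}
Every continuous map $\varphi:\T^d\to\T$ which is not linear satisfies
\[
\limsup_{n\to\infty}\frac{\n{e^{in\varphi}}_{A(\T^d)}}{\log n}\geq\frac2\pi,
\]
and equality occurs for some $\varphi$.
\end{corollary}

\begin{proof}
If the upper limit is finite, then $\varphi$ has the form in Theorem \ref{ThmCritical}, with $l\neq0$ and $g$ nonconstant. Lemma \ref{LemPL} gives the inequality. Proposition \ref{PropAbs}, applied to the first coordinate, gives a case of equality.
\end{proof}

It also identifies the changes of variable that cost no more than a logarithmic weight.

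\begin{corollary}
For a continuous map $\varphi:\T\to\T$, the following are equivalent.
\begin{enumerate}
\item $f\circ\varphi\in A(\T)$ for every continuous $f$ with $\sum_n|\hat f(n)|\log(2+|n|)<\infty$.
\item $\varphi$ is piecewise linear.
\end{enumerate}
\end{corollary}

\begin{proof}
By the closed graph theorem, (1) implies that $f\mapsto f\circ\varphi$ is bounded from the weighted space into $A(\T)$. Testing on characters gives $\n{e^{in\varphi}}_{A(\T)}=O(\log(2+|n|))$. Conversely, this estimate implies (1) by summing the Fourier series of $f$. By Theorem \ref{ThmCritical}, the estimate is equivalent to (2).
\end{proof}

\end{document}
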